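\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{indentfirst}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Remark}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathfrak M}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\lng}{\langle}
\newcommand{\rng}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The critical constant for inversion of $L^p$ Fourier multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
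We consider the algebra of Fourier multipliers of $L^p(G)$, where $G$ is an infinite locally compact abelian group and $1<p<\infty$, $p\ne2$. A multiplier that is bounded away from zero need not be invertible in this algebra. We determine Nikolski's critical constant for it. Namely, the conditions $\|m\|\le1$ and $|m|\ge\delta$ give a bound for the multiplier norm of $1/m$ if and only if $\delta>1/C_p$, where $C_p$ is Franchetti's constant, the norm of the centring operator $f\mapsto f-\int f$ on $L^p[0,1]$. The bound does not depend on $G$. The critical constant was previously known in the limiting case $p=1$, where it equals $1/2$. We also find the largest disc about the origin on which the resolvents of such multipliers are locally uniformly bounded, and the sharp bound for $1/m$ under the condition $\re m\ge\delta$. On the circle, we construct non-invertible multipliers for every $\delta<1/C_p$.
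\end{abstract}

\textit{Keywords and phrases}: Fourier multipliers, the Wiener--Pitt phenomenon, invisible spectrum, norm-controlled inversion, critical constant, Franchetti's constant.

\section{Introduction}

This paper answers the following question. How far from zero must a Fourier multiplier stay, in comparison with its norm, for its reciprocal to be a multiplier of controlled norm?

Let $G$ be a locally compact abelian (LCA) group with dual group $\Gamma$. Recall that $m\in L^\infty(\Gamma)$ is called an \textit{$L^p$ multiplier} if the operator $T_m$, defined by $\widehat{T_mf}=m\hat f$, is bounded on $L^p(G)$. We write $\|m\|$ for the norm of this operator, and we set $\|m\|=\infty$ if it is unbounded. The multipliers form a commutative Banach algebra $M_p(\Gamma)$. Here $M_2(\Gamma)=L^\infty(\Gamma)$, and $M_1(\Gamma)$ consists of the Fourier--Stieltjes transforms of finite measures on $G$.

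Wiener and Pitt \cite{WP} discovered that a measure whose transform is bounded away from zero may fail to be invertible. They also showed that this cannot happen when the singular continuous part of the measure is dominated by its discrete part. Igari \cite{Ig1}, \cite{Ig2} and Zafran \cite{Za} proved that such an ``invisible spectrum'' is present for $1<p<\infty$, $p\ne2$, as well.

A quantitative theory of this phenomenon was started by Nikolski \cite{Ni}. For $0<\delta\le1$ let
\[
\B_p(\delta,G):=\bigl\{m\in M_p(\Gamma):\ \|m\|\le1,\ |m|\ge\delta\ \text{a.e.}\bigr\}.
\]
The \textit{majorant} and the \textit{critical constant} of the algebra are
\[
c_p(\delta,G):=\sup_{m\in\B_p(\delta,G)}\|1/m\|,\qquad \delta_p(G):=\inf\{\delta:\ c_p(\delta,G)<\infty\}.
\]
Nikolski proved that $1/2\le\delta_1(G)\le1/\sqrt2$ for infinite $G$, and that $c_1(\delta,G)\le(2\delta^2-1)^{-1}$ for $\delta>1/\sqrt2$. Ohrysko and Wasilewski \cite{OW} showed that $\delta>1/2$ is enough for invertibility. Recently Ohrysko \cite{Oh} obtained norm control in the same range, so that $\delta_1(G)=1/2$.

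For $L^p$ multipliers, the questions of locating the spectrum and of estimating the majorant are discussed by Nikolski and Verbitsky in the introduction to \cite{NV}, a paper which then treats weighted $L^2$ spaces. We are not aware of any earlier result that gives even the inequality $\delta_p(G)<1$ for some $p\in(1,2)$. The arguments for measures use the additivity of the norm on mutually singular parts, and this property has no counterpart for $p>1$.

In this article we compute $\delta_p(G)$ for every infinite $G$ and every $p\in(1,\infty)$, $p\ne2$. The answer is $1/C_p$, where $C_p$ is a constant from the theory of minimal projections. The proof keeps the principle of Wiener and Pitt that the discrete part governs invertibility. We show that the correlation measure of a multiplier is discrete, with a uniform bound for its small atoms. A Ramsey argument then reduces the problem to a martingale transform with three parameters, whose norm we estimate from below by means of superharmonic functions.

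The article is organized as follows. In Section~2 we recall the closest known results and state the new ones. Section~3 collects the classical tools and the statements of our lemmata. Section~4 contains all the proofs.

We use the following notation. The circle $\T=\R/2\pi\Z$ and its powers carry the normalized Haar measure, and $e_\xi(t):=e^{i\xi\cdot t}$ for $\xi\in\Z^n$, $t\in\T^n$. Translations are denoted by $(S_gf)(t):=f(t+g)$. All function spaces are complex, $p':=p/(p-1)$, and $\lng f,h\rng:=\int fh$. For $x\in L^p$ we set $x^*:=\bar x|x|^{p-2}$, with $x^*=0$ where $x=0$. A bounded operator $A$ on $L^p$ is \textit{accretive} if $\re\lng Ax,x^*\rng\ge0$ for all $x$. On $\Gamma$, ``a.e.'' means ``locally almost everywhere''. We recall that $M_p=M_{p'}$ isometrically, that $\|m\|_\infty\le\|m\|$, and that $\|m\|$ is unchanged by translation, reflection and complex conjugation of $m$. For discrete $\Gamma$ the balls of $M_p(\Gamma)$ are closed under pointwise convergence.

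\section{Criteria for invertibility in $M_p$}

We begin with the known result for measures, due to Nikolski \cite{Ni} and Ohrysko \cite{Oh}.

\begin{Theorem}\label{th_measures}
For every infinite LCA group $G$ we have $\delta_1(G)=1/2$. For $\delta>1/2$ the majorant $c_1(\delta,G)$ has a bound independent of $G$.
\end{Theorem}

Let $\mathcal Ef:=\int_0^1f(t)\,dt$, regarded as a constant function on $[0,1]$. For $\delta>0$ and $0\le\lambda\le\delta$ we define
\[
N_p(\delta,\lambda):=\bigl\|\delta(I-\mathcal E)+\lambda\mathcal E\bigr\|_{L^p[0,1]\to L^p[0,1]},\qquad C_p:=N_p(1,0).
\]
Franchetti \cite{Fr} (see also \cite{Mo}, \cite{SS}) proved that
\[
C_p=\max_{0<\alpha<1}\bigl(\alpha^{p-1}+(1-\alpha)^{p-1}\bigr)^{1/p}\bigl(\alpha^{p'-1}+(1-\alpha)^{p'-1}\bigr)^{1/p'}.
\]
We have $C_2=1$, $C_p>1$ for $p\ne2$, and $C_p\to2$ as $p\to1$ or $p\to\infty$. These quantities occur in the following theorem of Shargorodsky and Sharia \cite{SS}, which is the closest operator-theoretic result known to us.

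\begin{Theorem}\label{th_SS}
If $\gamma$ is an eigenvalue of a compact operator $K$ on $L^p[0,1]$, then $\|I-K\|\ge\|I-\gamma\mathcal E\|$. In particular, $\|I-K\|\ge C_p$ whenever $I-K$ is not invertible.
\end{Theorem}

Neither of these two theorems is used in our proofs. From now on $1<p<\infty$ and $p\ne2$. The main result of the article is the following.

\begin{Theorem}\label{th_main}
Let $G$ be an infinite LCA group. Then $c_p(\delta,G)<\infty$ if and only if $\delta>1/C_p$. In particular,
\[
\delta_p(G)=1/C_p.
\]
For $\delta>1/C_p$ the majorant has a bound that depends only on $p$ and $\delta$.
\end{Theorem}

So every multiplier with $\|m\|<C_p\operatorname{ess\,inf}|m|$ is invertible in $M_p(\Gamma)$, with no regularity assumption on $m$. The critical constant tends to the value $1/2$ of Theorem~\ref{th_measures} as $p\to1$, and it tends to $1$ as $p\to2$.\\

\noindent\textbf{Example 1.} Franchetti's formula gives $C_3=\frac13(17+7\sqrt7)^{1/3}$ and $C_4=(1+2/\sqrt3)^{1/4}$. Hence, for $G=\T^d$, $\R^d$ or $\Z^d$ and every $d$,
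\[
\delta_3(G)=\delta_{3/2}(G)=0.9126\ldots,\qquad \delta_4(G)=\delta_{4/3}(G)=0.8253\ldots\qquad\Box
\]

On the circle, invertibility itself fails below the critical constant. This is a sharp form of the theorem of Igari and Zafran.

\begin{Proposition}\label{pr_circle}
For every $\delta<1/C_p$ there exists $m\in\B_p(\delta,\T)$ such that $1/m\notin M_p(\Z)$.
\end{Proposition}

We next describe how close to zero the spectrum can come. The function $N_p(\delta,\cdot)$ is convex, is at least $\delta$, and equals $\delta C_p$ at $0$ and $\delta$ at $\delta$. By the triangle inequality and convexity,
\begin{equation}\label{eq_N}
\delta C_p-\lambda\le N_p(\delta,\lambda)\le\delta C_p-\lambda(C_p-1).
\end{equation}
Thus for $1/C_p<\delta<1$ there is a unique $\lambda_p(\delta)\in(0,\delta)$ with $N_p(\delta,\lambda_p(\delta))=1$. We have $N_p(\delta,\lambda)>1$ for smaller $\lambda$ and $N_p(\delta,\lambda)<1$ for larger $\lambda$. Moreover,
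\[
C_p\delta-1\le\lambda_p(\delta)\le\frac{C_p\delta-1}{C_p-1}.
\]

\begin{Theorem}\label{th_resolvent}
Let $1/C_p<\delta<1$ and $0\le\varrho<\lambda_p(\delta)$. There is a constant $C=C(p,\delta,\varrho)$ such that
\[
\|(m-z)^{-1}\|\le C
\]
for every LCA group $G$, every $m\in\B_p(\delta,G)$ and all $|z|\le\varrho$. The radius $\lambda_p(\delta)$ is sharp: for every infinite $G$,
\begin{equation}\label{eq_powers}
\inf_{k\in\N}\ \sup_{m\in\B_p(\delta,G)}\|m^{-k}\|^{1/k}=\lim_{k\to\infty}\ \sup_{m\in\B_p(\delta,G)}\|m^{-k}\|^{1/k}=\frac1{\lambda_p(\delta)}.
\end{equation}
\end{Theorem}

For multipliers with values in a half-plane we find the best bound for the inverse itself.

\begin{Theorem}\label{th_explicit}
Let $1/C_p<\delta<1$. If $\|m\|\le1$ and $\re m\ge\delta$ a.e., then $\|1/m\|\le1/\lambda_p(\delta)$. This bound is best possible for every infinite $G$. Consequently, for $C_p^{-1/2}<\delta<1$ and every $G$,
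\[
c_p(\delta,G)\le\frac1{\lambda_p(\delta^2)}\le\frac1{C_p\delta^2-1}.
\]
\end{Theorem}

As $p\to1$, the last expression becomes Nikolski's bound $(2\delta^2-1)^{-1}$.

\begin{Remark}
The constant $C$ in Theorem~\ref{th_resolvent} comes from a compactness argument, so we have no explicit bound for $c_p(\delta,G)$ when $1/C_p<\delta\le C_p^{-1/2}$. By \eqref{eq_powers}, $c_p(\delta,G)\ge1/\lambda_p(\delta)$ for infinite $G$. We do not know whether equality holds.
\end{Remark}

\section{Auxiliary theorems and lemmata}

By duality $N_p=N_{p'}$, and all our statements are unchanged when $p$ is replaced by $p'$. We therefore assume for the rest of the paper that $1<p<2$.

The following transference theorem is due to de Leeuw \cite{dL}, Saeki \cite{Sa} and Lohou\'e \cite{Lo}.

\begin{Theorem}\label{th_transfer}
Let $\iota:\Gamma'\to\Gamma$ be a continuous homomorphism of LCA groups, and let $u$ be a bounded continuous function on $\Gamma$. Then $\|u\circ\iota\|\le\|u\|$, with equality if $\iota$ has dense range.
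\end{Theorem}

We also need five classical facts.
\begin{enumerate}
\item[(F1)] (See \cite{MZ}.) For a bounded operator $T$ on $L^p$,
$\bigl\|(\sum_j|Tf_j|^2)^{1/2}\bigr\|_p\le\|T\|\,\bigl\|(\sum_j|f_j|^2)^{1/2}\bigr\|_p$.
\item[(F2)] (See \cite{LP}.) A bounded operator $A$ on $L^p$ is accretive if and only if $\|e^{-tA}\|\le1$ for all $t\ge0$. In that case $I+A$ is invertible and $\|(I+A)^{-1}\|\le1$.
\item[(F3)] (See \cite{SZ}.) Finitely many commuting bounded operators on a non-zero complex Banach space have a joint approximate eigenvalue.
\item[(F4)] (See \cite{HJ}.) Given a finite alphabet $\mathcal A$ and $r,l\in\N$, for all large $d$ every colouring of $\mathcal A^d$ in $r$ colours has a monochromatic $l$-dimensional combinatorial subspace.
\item[(F5)] (Trigonometric convexity, see \cite{Le}.) Let $r^pg(\phi)$ be a superharmonic function of $re^{i\phi}$, not identically $+\infty$. Then $g''+p^2g\le0$ in the sense of distributions, $g$ is finite and continuous, and for $\phi_1,\phi_2>0$ with $\phi_1+\phi_2\le\pi/p$,
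\begin{equation}\label{eq_trig}
g(\phi-\phi_1)\sin p\phi_2+g(\phi+\phi_2)\sin p\phi_1\le g(\phi)\sin p(\phi_1+\phi_2).
\end{equation}
\end{enumerate}

The first lemma reduces upper estimates to the groups $\Gamma=\Z^n$.

\begin{Lemma}\label{lm_transfer}
Let $u\in L^\infty(\Gamma)$ and $K\ge0$. Then $\|u\|\le K$ if and only if, for every $n$ and every homomorphism $\iota:\Z^n\to\Gamma$, the function $\kappa\mapsto u(\xi+\iota\kappa)$ has norm at most $K$ in $M_p(\Z^n)$ for a.e. $\xi\in\Gamma$.
\end{Lemma}

The next two lemmata produce the examples. The reduction to two-valued variables in part $(a)$ was used for $\lambda=0$ by M\'ori \cite{Mo}.

\begin{Lemma}\label{lm_two}
Let $\delta>0$ and $0\le\lambda\le\delta$.
\begin{enumerate}
\item[$(a)$] $N_p(\delta,\lambda)$ is the least $K\ge\delta$ such that $\|\lambda+\delta\zeta\|_p\le K\|1+\zeta\|_p$ for all real two-valued random variables $\zeta$ with mean zero.
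\item[$(b)$] If $A$ is accretive on an $L^p$ space, then $\|\delta I-(\delta-\lambda)(I+A)^{-1}\|\le N_p(\delta,\lambda)$.
\end{enumerate}
\end{Lemma}

\begin{Lemma}\label{lm_example}
Let $G$ be infinite and $\eta>0$. There exist $a\in M_p(\Gamma)$ and a unit vector $x\in L^p(G)$ such that $T_a$ is accretive and the multiplier $R:=1/(1+a)$ satisfies
\[
\|R\|\le1,\qquad|R|\le\eta,\qquad\|T_Rx-x\|_p\le\eta.
\]
\end{Lemma}

For a bounded function on $\Z^n$, let $\MM$ denote the limit of its averages over the cubes $[-N,N]^n$ along a fixed free ultrafilter on $\N$. This mean is invariant under translations and under reflection. If $|m|\le1$, then $\xi\mapsto\MM(m(\cdot+\xi)\bar m)$ is positive definite. So there is a positive measure $\tau$ on $\T^n$ of mass at most $1$, the \textit{correlation measure} of $m$, such that
\begin{equation}\label{eq_tau}
\MM\Bigl|\sum_\xi c_\xi\,m(\cdot+\xi)\Bigr|^2=\int_{\T^n}\Bigl|\sum_\xi c_\xi e^{i\xi\cdot g}\Bigr|^2d\tau(g)
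\end{equation}
for all finite sums. Part $(a)$ of the next lemma is our substitute for the discrete part of a measure. It rests on the principle that bounded convolution operators on $L^s$, $s<1$, are discrete (see \cite{Ob}).

\begin{Lemma}\label{lm_discrete}
Let $m\in M_p(\Z^n)$, $\|m\|\le1$, and let $\tau$ be its correlation measure.
\begin{enumerate}
\item[$(a)$] For $0<\e<1$ there is a set $F$ of at most $\e^{-p/(2-p)}$ points with $\tau(\T^n\setminus F)\le\e$.
\item[$(b)$] Let $y$ be a trigonometric polynomial with $\|y\|_p=1$, and put $\varphi(\theta):=\lng T_{m(\cdot+\theta)}y,y^*\rng$, $\theta\in\Z^n$. Then $\|\varphi\|\le1$, $\MM\varphi=\MM m$, and for every $\xi_0\in\Z^n$,
\[
\MM|\varphi-m(\cdot+\xi_0)|^2=\int_{\T^n}\bigl|\lng S_gy,y^*\rng-e^{i\xi_0\cdot g}\bigr|^2d\tau(g).
\]
\end{enumerate}
\end{Lemma}

Let $D_n$ be the set of non-zero vectors of $\Z^n$ whose last non-zero coordinate equals $1$. Let $D_n(K)$ consist of those with all coordinates in $[-K,K]$. The following is a version of Deuber's theorem \cite{De}, which we prove in the form that we need.

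\begin{Lemma}\label{lm_ramsey}
For all $n,K,r\in\N$ there exist $d,L\in\N$ with the following property. For every colouring of $D_d(L)$ in $r$ colours, some homomorphism $\Z^n\to\Z^d$ maps $D_n(K)$ into a single colour class.
\end{Lemma}

We call a triple $(z,c_+,c_-)\in\CC^3$ \textit{admissible} if for every $n$ there exists $\psi\in M_p(\Z^n)$ with
\[
\|\psi\|\le1,\qquad\psi(0)=z,\qquad\psi=c_+\ \text{on }D_n,\qquad\psi=c_-\ \text{on }-D_n.
\]
The last two lemmata are the key steps of the proof.

\begin{Lemma}\label{lm_model}
Let $m_k\in\B_p(\delta,\T^{n_k})$, $k\in\N$. Suppose that $\|T_{m_k}x_k-zx_k\|_p\to0$ for some $z\in\CC$ and some unit vectors $x_k\in L^p(\T^{n_k})$. Then there is an admissible triple $(z,c_+,c_-)$ with $|c_\pm|\ge\delta$.
\end{Lemma}

\begin{Lemma}\label{lm_key}
Let $1/C_p<\delta<1$. If $(z,c_+,c_-)$ is admissible and $|c_\pm|\ge\delta$, then $|z|\ge\lambda_p(\delta)$.
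\end{Lemma}

The passage from multipliers on tori to martingale transforms goes back to Bourgain \cite{Bo}. The use of homogeneous superharmonic majorants follows Pichorides \cite{Pi} and Hollenbeck, Kalton and Verbitsky \cite{HKV}.

\section{Proofs}

\textbf{Proof of Lemma \ref{lm_transfer}.} Let $k$ run over the probability densities in $C_c(\Gamma)$. By averaging translates in one direction and by a weak$^*$ limit in the other, $\|u\|\le K$ if and only if $\|u*k\|\le K$ for all $k$. The function $u*k$ is continuous. By Theorem~\ref{th_transfer}, its norm does not change when $\Gamma$ is given the discrete topology. Since a trigonometric polynomial has finite spectrum, the same theorem shows that this norm is the supremum of $\|(u*k)(\xi+\iota\,\cdot)\|$ over all $n$, $\iota$ and $\xi$.

For trigonometric polynomials $f,h$ on $\T^n$ with $\|f\|_p=\|h\|_{p'}=1$, put
\[
b(\xi):=\sum_\kappa u(\xi+\iota\kappa)\hat f(\kappa)\hat h(-\kappa).
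\]
Thus $\|u\|\le K$ if and only if $|b*k|\le K$ for all $k,\iota,f,h$. This holds if and only if $|b|\le K$ a.e. for all $\iota,f,h$. For fixed $\iota$, a countable dense set of pairs $(f,h)$ suffices.\quad$\Box$\\

\textbf{Proof of Lemma \ref{lm_two}.} A two-valued $\zeta$ with mean zero takes values $-a<0<b$ with probabilities $b/(a+b)$ and $a/(a+b)$. So for any function $v$,
\begin{equation}\label{eq_twopoint}
\E v(\zeta)=\frac{ab}{a+b}\Bigl(\frac{v(-a)}a+\frac{v(b)}b\Bigr).
\end{equation}
The inequality in $(a)$ clearly holds with $K=N_p(\delta,\lambda)$. Conversely, suppose that it holds with some $K\ge\delta$, and put $v(t):=|\lambda+\delta t|^p-K^p|1+t|^p$. By \eqref{eq_twopoint}, $\sup_{b>0}v(b)/b\le\inf_{a>0}(-v(-a)/a)$. Hence there is $\gamma\in\R$ with $v(t)\le-\gamma t$ for all real $t$. Taking $t=-1$ gives $\gamma\ge0$. By homogeneity,
\begin{equation}\label{eq_pointwise}
|\lambda x+\delta y|^p\le K^p|x+y|^p-\gamma\re\bigl(y\bar x|x|^{p-2}\bigr)
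\end{equation}
for real $x,y$.

For complex $x,y$, we apply this to $\re(e^{i\theta}x)$ and $\re(e^{i\theta}y)$ and integrate in $\theta$. We use the identity $\int_\T|\re(e^{i\theta}u)|^pd\theta=\mathrm{const}\cdot|u|^p$, and also its derivative at $t=0$ for $u=x+ty$. This gives \eqref{eq_pointwise} for complex $x,y$. Therefore, in any $L^p$ space,
\[
\re\lng y,x^*\rng\ge0\quad\Longrightarrow\quad\|\lambda x+\delta y\|_p\le K\|x+y\|_p.
\]
The choice $x=\mathcal Ef$, $y=f-\mathcal Ef$ gives $N_p(\delta,\lambda)\le K$, which proves $(a)$. The choice $K=N_p(\delta,\lambda)$, $x=(I+A)^{-1}f$, $y=Ax$ proves $(b)$.\quad$\Box$\\

\textbf{Proof of Lemma \ref{lm_example}.} If $G$ has elements of infinite or arbitrarily large order, we put $H:=\Z$. Otherwise $G$ has bounded exponent, so for some prime $q$ it contains $(\Z/q\Z)^N$ for all $N$, and we put $H:=\Z/q\Z$. In both cases, for every $N$ and every finite $Q\subset H^N$ there is a homomorphism $H^N\to G$ that is injective on $Q$.

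On $\ell^p(H)$ consider $B:=\frac i2(S_1+S_{-1})$, whose symbol is purely imaginary, and let
\[
w:=\sup_{\|x\|_p=1}\re\lng Bx,x^*\rng.
\]
If $x(0)=1$, $x(1)=it$ with $0<t<1$, and $x=0$ elsewhere, then $\lng Bx,x^*\rng$ is a positive multiple of $t^{p-1}-t$. Thus $w>0$.

Fix $\e>0$, and choose a finitely supported unit vector $x_0$ such that $b:=\lng Bx_0,x_0^*\rng$ satisfies $\re b>w-\e$. The operator $A_0:=(w+i\im b)I-B$ is accretive, and
\[
A_0x_0=(w-\re b)x_0+y,\qquad y:=bx_0-Bx_0,\qquad\lng y,x_0^*\rng=0.
\]
Let $A_N$ be the operator on $\ell^p(H^N)$ obtained by averaging the $N$ copies of $A_0$ that act in the separate coordinates. It is accretive, and its symbol has real part $w$. With $X:=x_0^{\otimes N}$,
\[
A_NX=(w-\re b)X+\frac1N\sum_{j=1}^Nx_0^{\otimes(j-1)}\otimes y\otimes x_0^{\otimes(N-j)}.
\]
Write $y=y'+y''$, where $y'$ is the restriction of $y$ to the support of $x_0$. The terms containing $y''$ have disjoint supports, so they contribute $N^{1/p-1}\|y''\|_p$ to the norm. The terms containing $y'$ add up to $X(h)\cdot\frac1N\sum_j(y'/x_0)(h_j)$. Under the probability measure $|X|^p$, the summands here are independent, bounded and of mean zero. So this part has norm $O(N^{-1/2})$. Hence $\|A_NX\|_p\le2\e$ for large $N$.

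We have $A_N=\sum_h\alpha_hS_h$, a finite sum. Let $Q$ be the union of the supports of $X$ and of the $S_hX$ with $\alpha_h\ne0$, and let $\iota:H^N\to G$ be a homomorphism injective on $Q$. Put $A:=\sum_h\alpha_hS_{\iota h}$ on $L^p(G)$. Its symbol has real part $w$. By (F2) and Theorem~\ref{th_transfer}, applied to the symbol of $e^{-tA_N}$, the operator $A$ is accretive.

Choose a compact neighbourhood $V$ of zero such that the sets $\iota h+V$, $h\in Q$, are disjoint. Then $x:=|V|^{-1/p}\sum_hX(h)\mathbf 1_{\iota h+V}$ is a unit vector with $\|Ax\|_p\le2\e$. Take $\e:=\eta^2w/2$ and $T_a:=A/(\eta w)$. Then $\re a=1/\eta$, so $|R|\le\eta$. Finally, $\|R\|\le1$ by (F2), and $\|T_Rx-x\|_p=\|T_RT_ax\|_p\le\eta$.\quad$\Box$\\

\textbf{Proof of Lemma \ref{lm_discrete}.} $(a)$ For a trigonometric polynomial $h$,
\[
|T_m(e_\theta h)(t)|=\Bigl|\sum_\xi\hat h(\xi)e^{i\xi\cdot t}m(\theta+\xi)\Bigr|.
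\]
By \eqref{eq_tau}, the averages of $|T_m(e_\theta h)(t)|^2$ over $\theta$ in the cubes converge along the ultrafilter to $\int|h(t+g)|^2d\tau(g)$, uniformly in $t$. So (F1) gives
\begin{equation}\label{eq_square}
\int_{\T^n}\Bigl(\int_{\T^n}|h(t+g)|^2d\tau(g)\Bigr)^{p/2}dt\le\|h\|_p^p.
\end{equation}
By uniform approximation this holds for all continuous $h$.

Let $A_1,\ldots,A_l$ be disjoint compact sets of positive $\tau$-measure. If $h\ne0$ is supported in a small enough ball, then the functions $t\mapsto\int_{A_j}|h(t+g)|^2d\tau(g)$ have disjoint supports. Since $p/2<1$, Jensen's inequality gives
\[
\Bigl(\int_{A_j}|h(t+g)|^2d\tau(g)\Bigr)^{p/2}\ge\tau(A_j)^{p/2-1}\int_{A_j}|h(t+g)|^pd\tau(g).
\]
Integrating in $t$ and using \eqref{eq_square}, we obtain $\sum_j\tau(A_j)^{p/2}\le1$. By regularity, the same is true for every countable family of disjoint Borel sets.

Let $F$ be the set of atoms of mass at least $\e_1:=\e^{2/(2-p)}$. It has at most $\e_1^{-p/2}=\e^{-p/(2-p)}$ points. Every other point has a neighbourhood of measure less than $\e_1$. So $\T^n\setminus F$ is a countable disjoint union of Borel sets $A_j$ with $\tau(A_j)<\e_1$. Therefore $\tau(\T^n\setminus F)\le\e_1^{1-p/2}\sum_j\tau(A_j)^{p/2}\le\e$.

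$(b)$ We have $\varphi=\sum_\xi c_\xi m(\cdot+\xi)$ with $c_\xi:=\hat y(\xi)\lng e_\xi,y^*\rng$. Here $\sum_\xi c_\xi e^{i\xi\cdot g}=\lng S_gy,y^*\rng$, and in particular $\sum_\xi c_\xi=1$. This gives both formulas for the means. For trigonometric polynomials $f$ and $h$,
\[
\lng T_\varphi f,h\rng=\int_{\T^n}\bigl\lng T_m(y\,S_sf),\,y^*S_sh\bigr\rng\,ds.
\]
By H\"older's inequality, the modulus of the right-hand side is at most $\|f\|_p\|h\|_{p'}$. So $\|\varphi\|\le1$.\quad$\Box$\\

\textbf{Proof of Lemma \ref{lm_ramsey}.} We first prove, by induction on $n$, a weaker statement: there is a homomorphism $\iota$ mapping $D_n(K)$ into $D_d(L)$ such that the colour of $\iota\kappa$ depends only on the position of the last non-zero coordinate of $\kappa$. For $n=1$ we take $d=L=1$.

Suppose that $d',L'$ serve for $n-1$, and put $L:=nKL'$. We apply (F4), with the alphabet $\{-L,\ldots,L\}$, to the vectors of $D_d(L)$ whose $d$-th coordinate is $1$. For large $d$ we obtain vectors $u_0,u_1,\ldots,u_{d'}$ such that all the vectors
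\[
u_0+\sum_{l=1}^{d'}k_lu_l,\qquad|k_l|\le L,
\]
belong to $D_d(L)$ and have the same colour. Here $u_1,\ldots,u_{d'}$ are the indicators of disjoint non-empty subsets of $\{1,\ldots,d-1\}$, which we number in the order of their largest elements. Then $\iota_1(k):=\sum_lk_lu_l$ maps $D_{d'}(L')$ into $D_d(L)$.

The induction hypothesis, applied to the colouring pulled back by $\iota_1$, gives $\iota_2:\Z^{n-1}\to\Z^{d'}$. If the coordinates of $\kappa'\in\Z^{n-1}$ are bounded by $K$, then those of $\iota_2\kappa'$ are bounded by $L$. So $\iota(\kappa',k):=\iota_1\iota_2\kappa'+ku_0$ has the required property.

To prove the lemma, we use the weaker statement with $rn$ in place of $n$, and keep $n$ positions that have the same colour.\quad$\Box$\\

\textbf{Proof of Lemma \ref{lm_model}.} \textit{Step 1.} We show that for every $\gamma>0$ there is a multiplier $\varphi$ on one of the groups $\Z^{n_k}$ such that
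\begin{equation}\label{eq_step1}
\|\varphi\|\le1,\qquad|\varphi(0)-z|\le\gamma,\qquad\MM\mathbf 1_{\{|\varphi|<\delta-\gamma\}}\le\gamma.
\end{equation}
Fix $\e\in(0,1)$ with $\e\le\gamma$ and $8\e\le\gamma^3$. By Lemma~\ref{lm_discrete}$(a)$ there is $r$, independent of $k$, such that the correlation measure of $m_k$ has mass at most $\e$ outside some points $g_{k,1},\ldots,g_{k,r}$. Let $\Phi$ be a smooth function on $\T^r$ with $\Phi(0)=1$ and support in $[-\e,\e]^r$. Choose $\eta\in(0,\e)$ with
\[
\eta\sum_{\nu\in\Z^r}(|\nu_1|+\ldots+|\nu_r|)\,|\hat\Phi(\nu)|<1.
\]

Consider the ultraproduct of the spaces $L^p(\T^{n_k})$ along a free ultrafilter. The operator $(T_{m_k})_k-zI$ has a non-zero kernel there. This kernel is invariant under the $r$ commuting isometries $(S_{g_{k,j}})_k$. We apply (F3) on the kernel and pass to representatives. This gives an index $k$, a point $\omega\in\T^r$ and a trigonometric polynomial $y$ with $\|y\|_p=1$ such that, writing $m=m_k$ and $g_j=g_{k,j}$,
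\[
\|T_my-zy\|_p<\eta,\qquad\|S_{g_j}y-e^{i\omega_j}y\|_p<\eta,\quad j=1,\ldots,r.
\]

The operator $\Pi:=\sum_\nu\hat\Phi(\nu)e^{-i\nu\cdot\omega}S_{g_1}^{\nu_1}\cdots S_{g_r}^{\nu_r}$ satisfies $\|\Pi y-y\|_p<1$ by the choice of $\eta$. So its symbol $\Phi(\xi\cdot g_1-\omega_1,\ldots,\xi\cdot g_r-\omega_r)$ is non-zero at some $\xi=\xi_0$. This means that $|e^{i\xi_0\cdot g_j}-e^{i\omega_j}|\le\e$ for all $j$.

Let $\varphi$ be the multiplier from Lemma~\ref{lm_discrete}$(b)$. Then $\|\varphi\|\le1$, $|\varphi(0)-z|<\eta$, and
\[
\MM|\varphi-m(\cdot+\xi_0)|^2\le(\eta+\e)^2+4\e\le8\e\le\gamma^3.
\]
Since $|m|\ge\delta$, Chebyshev's inequality gives \eqref{eq_step1}.

\textit{Step 2.} Fix $n$, and split the closed unit bidisc of $\CC^2$ into finitely many sets of diameter at most $1/n$. Let $d,L$ be given by Lemma~\ref{lm_ramsey} for this number of colours and for $K=n$. Take $\varphi$ from Step~1 with $\gamma\le1/n$ and $2(2L+1)^d\gamma<1$.

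We choose $\theta_1,\ldots,\theta_d\in\Z^{n_k}$ one after another so that
\[
\Bigl|\varphi\Bigl(\pm\Bigl(\theta_j+\sum_{l<j}k_l\theta_l\Bigr)\Bigr)\Bigr|\ge\delta-\gamma\qquad\text{whenever }|k_l|\le L.
\]
This is possible because, by the invariance of $\MM$, the set of unsuitable $\theta_j$ has mean at most $2(2L+1)^d\gamma<1$. Put $\chi(\kappa):=\varphi(\sum_j\kappa_j\theta_j)$, $\kappa\in\Z^d$. We colour $\kappa\in D_d(L)$ according to the set that contains $(\chi(\kappa),\chi(-\kappa))$, and compose $\chi$ with the homomorphism given by Lemma~\ref{lm_ramsey}. By Theorem~\ref{th_transfer}, we obtain $\psi_n\in M_p(\Z^n)$ and numbers $c_\pm^{(n)}$ with
\[
\|\psi_n\|\le1,\quad|\psi_n(0)-z|\le\tfrac1n,\quad\delta-\tfrac1n\le|c_\pm^{(n)}|\le1,\quad|\psi_n-c_\pm^{(n)}|\le\tfrac1n\ \text{ on }\pm D_n(n).
\]
Along a subsequence we have $c_\pm^{(n)}\to c_\pm$, and for every $j$ the restrictions of $\psi_n$ to $\Z^j\times\{0\}$ converge pointwise. The limits show that $(z,c_+,c_-)$ is admissible.\quad$\Box$\\

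\textbf{Proof of Lemma \ref{lm_key}.} Suppose that $|z|<\lambda_p(\delta)$. Then $s_0:=|z|/\delta<1$ and $N_p(\delta,|z|)>1$.

\textit{Step 1: a two-valued variable.} By Lemma~\ref{lm_two}$(a)$, there is a variable $\zeta$ with mean zero and values $-a<0<b$ such that the convex function $q(s):=\E|s+\zeta|^p$ satisfies $\delta^pq(s_0)>q(1)$. In particular $q(s_0)>q(1)$, so $q'<0$ on $(-\infty,s_0]$. The inequality $q'(0)<0$ reads $ab^{p-1}<ba^{p-1}$. Since $p<2$, it gives
\begin{equation}\label{eq_ba}
b>a.
\end{equation}
Moreover, $\delta^pq(s)>q(1)$ whenever $|s|\le s_0$. For such $s$, put $v(t):=\delta^p|s+t|^p-|1+t|^p$. Clearly $v(b)<0$, and so \eqref{eq_twopoint} yields
\begin{equation}\label{eq_v}
\frac{v(-a)}a+\frac{v(b)}b>0,\qquad v(-a)>0.
\end{equation}

\textit{Step 2: a martingale inequality.} Admissibility is preserved if we multiply the triple by a unimodular constant or interchange $c_+$ and $c_-$. So we may assume that $c_\pm=\rho_\pm e^{\mp i\beta}$ with $\rho_\pm\ge\delta$ and $0\le\beta\le\pi/2$. Put $\rho:=(\rho_++\rho_-)/2$ and $s:=\re z/\rho$. Then $|s|\le s_0$.

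Let $\mathcal M$ be the class of all functions
\[
M=\sum_{j=1}^nA_j(t_1,\ldots,t_{j-1})e^{it_j}\quad\text{on }\T^n,\qquad n\in\N,
\]
with bounded Borel $A_j$. The spectrum of $M$ lies in $D_n$. Hence, for real $\mu$ and for $\psi$ as in the definition of admissibility,
\[
T_\psi(\mu+\re M)=z\mu+\tfrac12\bigl(c_+M+c_-\overline M\bigr).
\]
Taking real parts and using $\rho\ge\delta$, we get
\begin{equation}\label{eq_mart}
\delta\bigl\|s\mu+\re(e^{-i\beta}M)\bigr\|_p\le\|\mu+\re M\|_p,\qquad\mu\in\R,\quad M\in\mathcal M.
\end{equation}

Suppose first that $\beta=0$. Define $M_0:=0$ and $M_{j+1}:=M_j+\dist(\re M_j,\{-a,b\})e^{it_{j+1}}$. Then $\re M_j$ is a martingale with values in $[-a,b]$. It converges, and its increments tend to zero in $L^2$. So its limit takes only the values $-a$ and $b$, and has the law of $\zeta$. Now \eqref{eq_mart} with $\mu=1$ gives $\delta^pq(s)\le q(1)$, a contradiction. We may therefore assume that $0<\beta\le\pi/2$.

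\textit{Step 3: a superharmonic majorant.} For $0<\alpha\le\beta$ and $Z\in\CC$, put
\[
V_\alpha(Z):=\delta^p|\im Z|^p-|\im(e^{i\alpha}Z)|^p,\qquad Z_\alpha:=1-se^{-i\alpha}.
\]
We have $\im Z_\beta=s\sin\beta$ and $\im(e^{i\beta}Z_\beta)=\sin\beta$. Applying \eqref{eq_mart} to $\mu=\sin\beta$ and $-ie^{i\beta}M$, we obtain $\E V_\beta(Z_\beta+M)\le0$ for all $M\in\mathcal M$. Let
\[
U(Z):=\sup_{M\in\mathcal M}\E V_\beta(Z+M).
\]
This function is lower semicontinuous and positively homogeneous of degree $p$. Also $U\ge V_\beta$ and $U(Z_\beta)\le0$.

We check that $U$ is superharmonic. By Lindel\"of's theorem, $U$ is the supremum of a sequence of continuous functions $U_l:=\E V_\beta(\cdot+M^{(l)})$ with $M^{(l)}\in\mathcal M$. Fix $Z$, $r>0$ and $k$. Choose $l(t)\le k$ measurably so as to maximize $U_l(Z+re^{it})$. The function $re^{it_1}+M^{(l(t_1))}(t_2,t_3,\ldots)$ belongs to $\mathcal M$. Hence
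\[
U(Z)\ge\int_\T\max_{l\le k}U_l(Z+re^{it})\,dt,
\]
and we let $k\to\infty$.

So (F5) applies to $g(\phi):=U(e^{i\phi})$. From \eqref{eq_trig} we draw two conclusions. First, if $\phi_0=\arg Z_\beta$, $\phi_1,\phi_2>0$ and $\phi_1+\phi_2\le\pi/p$, then
\begin{equation}\label{eq_first}
V_\beta(e^{i(\phi_0-\phi_1)})\sin p\phi_2+V_\beta(e^{i(\phi_0+\phi_2)})\sin p\phi_1\le0.
\end{equation}
Second, $g(\phi)+g(\phi+\pi/p)\le0$ for all $\phi$. With $H(\phi):=|\sin\phi|^p+|\sin(\phi+\pi/p)|^p$, this gives
\begin{equation}\label{eq_second}
\delta^pH(\phi)\le H(\phi+\beta)\qquad\text{for all }\phi.
\end{equation}

\textit{Step 4: comparison of a wedge with a segment.} For $0<\alpha\le\beta$, let $w:=(1-e^{-i\alpha})/Z_\alpha$. Direct computation gives
\begin{equation}\label{eq_line}
V_\alpha\bigl(Z_\alpha(1+tw)\bigr)=(\sin\alpha)^p\,v(t),\qquad t\in\R,
\end{equation}
and $|Z_\alpha|^2w=(1+s)(1-\cos\alpha)+i(1-s)\sin\alpha$. Thus $\re w>0$ and $\im w>0$. Write
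\[
1-aw=r_1e^{-i\phi_1},\qquad1+bw=r_2e^{i\phi_2},\qquad r_1,r_2>0,\quad\phi_1,\phi_2\in(0,\pi).
\]
The angles $\phi_1,\phi_2$ depend continuously on $\alpha$ and tend to $0$ as $\alpha\to0$. We claim that if $\phi_1+\phi_2\le\pi/p$ and $\phi_0=\arg Z_\alpha$, then
\begin{equation}\label{eq_claim}
V_\alpha(e^{i(\phi_0-\phi_1)})\sin p\phi_2+V_\alpha(e^{i(\phi_0+\phi_2)})\sin p\phi_1>0.
\end{equation}

Put $\Psi(t):=t^{-1}\im(1+tw)^p$, with the principal branch of the power. Then $b\Psi(b)=r_2^p\sin p\phi_2$ and $a\Psi(-a)=r_1^p\sin p\phi_1>0$. By \eqref{eq_line}, the left-hand side of \eqref{eq_claim} is a positive multiple of
\[
\frac{v(-a)}a\,\Psi(b)+\frac{v(b)}b\,\Psi(-a).
\]
In view of \eqref{eq_v}, it suffices to show that $\Psi(b)\ge\Psi(-a)$. Cauchy's formula for the function $((1+u)^p-1-pu)/u^2$ in $\CC\setminus(-\infty,-1]$ gives
\[
(1+u)^p=1+pu+u^2\int_1^\infty\frac{d\sigma(r)}{r+u},\qquad d\sigma(r):=\frac{|\sin\pi p|}\pi\,\frac{(r-1)^p}{r^2}\,dr.
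\]
Since $tw^2/(r+tw)=w-rw/(r+tw)$, it follows that
\[
\Psi(t)=\im w\cdot\Bigl(p+\int_1^\infty\Bigl(1-\frac{r^2}{|r+tw|^2}\Bigr)d\sigma(r)\Bigr).
\]
By \eqref{eq_ba} and $\re w>0$, we have $|r+bw|\ge|r-aw|$. So $\Psi(b)\ge\Psi(-a)$, and \eqref{eq_claim} is proved.

\textit{Step 5: conclusion.} If $\phi_1+\phi_2\le\pi/p$ for $\alpha=\beta$, then \eqref{eq_claim} contradicts \eqref{eq_first}. Otherwise $\phi_1+\phi_2=\pi/p$ for some $\alpha<\beta$. For this $\alpha$ the two sines in \eqref{eq_claim} are equal, and with $\phi:=\phi_0-\phi_1$ we get
\begin{equation}\label{eq_H}
\delta^pH(\phi)>H(\phi+\alpha).
\end{equation}

The function $f:=|\sin|^p$ is $C^1$ with absolutely continuous derivative, and it satisfies $f''+p^2f=p(p-1)|\sin|^{p-2}$. Integrating by parts twice, we find
\[
H(\phi)=(p-1)\int_0^{\pi/p}|\sin(\phi+u)|^{p-2}\sin pu\,du.
\]
So on the circle $\R/\pi\Z$ the function $H$ is a convolution of two non-negative functions, each symmetric and unimodal about a point. Such a convolution is again symmetric and unimodal: by the layer-cake formula it is enough to check this for the indicators of two arcs. Hence $H(\phi)=h(\dist(\phi,\phi_*))$, where $\phi_*=-\pi/(2p)$, the distance is taken on $\R/\pi\Z$, and $h$ is non-increasing on $[0,\pi/2]$.

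Let $d_1$ and $d_2$ be the distances from $\phi_*$ to $\phi$ and to $\phi+\alpha$. By \eqref{eq_H}, $d_1<d_2\le d_1+\alpha$. Since $\alpha<\beta\le\pi/2$, the interval $[d_1,d_2]$ lies in some interval $[d,d+\beta]\subset[0,\pi/2]$. Then
\[
\delta^pH(\phi_*+d)\ge\delta^ph(d_1)>h(d_2)\ge H(\phi_*+d+\beta),
\]
which contradicts \eqref{eq_second}.\quad$\Box$\\

\textbf{Proof of Theorems \ref{th_main} and \ref{th_resolvent}.} \textit{Upper estimates.} Let $1/C_p<\delta<1$ and $\varrho<\lambda_p(\delta)$. We claim that there is $C=C(p,\delta,\varrho)$ such that
\begin{equation}\label{eq_below}
\|x\|_p\le C\,\|T_mx-zx\|_p
\end{equation}
for all $n$, all $m\in\B_p(\delta,\T^n)$, all $x\in L^p(\T^n)$ and $|z|\le\varrho$. If not, then after passing to a subsequence along which $z$ converges, we are in the situation of Lemma~\ref{lm_model} with $|z|\le\varrho$. Lemma~\ref{lm_key} then gives $|z|\ge\lambda_p(\delta)$, a contradiction.

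The function $m-z$ does not vanish, because $|z|<\delta$. Applying \eqref{eq_below} to $x=T_{1/(m-z)}f$, where $f$ is a trigonometric polynomial, we get $\|(m-z)^{-1}\|\le C$ for $G=\T^n$.

Now let $G$ be arbitrary and $m\in\B_p(\delta,G)$. By Lemma~\ref{lm_transfer}, for every $\iota:\Z^n\to\Gamma$ we have $m(\xi+\iota\,\cdot)\in\B_p(\delta,\T^n)$ for a.e. $\xi$. The same lemma, applied to $u=(m-z)^{-1}$, gives $\|(m-z)^{-1}\|\le C$.

The case $z=0$ shows that $c_p(\delta,G)\le C(p,\delta,0)$. The value $\delta=1$ is covered by monotonicity in $\delta$. For $\varrho>0$, Cauchy's estimates for the resolvent give $\|m^{-k}\|\le C\varrho^{1-k}$. So the upper limit of the sequence in \eqref{eq_powers} is at most $1/\lambda_p(\delta)$.

\textit{Lower estimates.} Let $G$ be infinite, and let $0<\lambda<\delta<1$ satisfy $N_p(\delta,\lambda)<1$. Choose $\delta'>\delta$ with $N_p(\delta',\lambda)\le1$. With $R$ and $x$ from Lemma~\ref{lm_example}, put
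\[
m:=\delta'-(\delta'-\lambda)R.
\]
Then $\|m\|\le1$ by Lemma~\ref{lm_two}$(b)$, and $\re m\ge\delta$ if $\eta$ is small. Since $\delta'\le N_p(\delta',\lambda)\le1$, we also have $\|T_mx-\lambda x\|_p\le\eta$, and hence $\|T_m^kx\|_p\le\lambda^k+k\eta$. Letting $\eta\to0$, we obtain
\begin{equation}\label{eq_lower}
\sup\bigl\{\|m^{-k}\|:\ \|m\|\le1,\ \re m\ge\delta\bigr\}\ge\lambda^{-k},\qquad k\in\N.
\end{equation}
If $\delta\le1/C_p$, then by \eqref{eq_N} every $\lambda\in(0,\delta)$ is allowed, and so $c_p(\delta,G)=\infty$. If $\delta>1/C_p$, then every $\lambda\in(\lambda_p(\delta),\delta)$ is allowed, and this completes the proof of \eqref{eq_powers}.\quad$\Box$\\

\textbf{Proof of Theorem \ref{th_explicit}.} By Lemma~\ref{lm_transfer} it is enough to prove the bound for $G=\T^n$. The number $c:=\MM m$ satisfies $|c|\ge\delta$. Let $y$ be a trigonometric polynomial with $\|y\|_p=1$, and let $\varphi$ be as in Lemma~\ref{lm_discrete}$(b)$. For $d\in\N$ define
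\[
\psi(\kappa):=\MM_{\theta_1}\cdots\MM_{\theta_d}\,\varphi(\kappa_1\theta_1+\ldots+\kappa_d\theta_d),\qquad\kappa\in\Z^d,
\]
where the mean in $\theta_d$ is taken first. Then $\|\psi\|\le1$ by Theorem~\ref{th_transfer}, and $\psi(0)=\varphi(0)$. By the invariance of the mean, $\psi=\MM\varphi=c$ on $\pm D_d$. Thus $(\varphi(0),c,c)$ is admissible, and Lemma~\ref{lm_key} gives
\[
\|T_my\|_p\ge|\varphi(0)|\ge\lambda_p(\delta).
\]
Hence $\|1/m\|\le1/\lambda_p(\delta)$. Sharpness follows from \eqref{eq_lower}.

Finally, if $m\in\B_p(\delta,G)$, then $|m|^2=m\bar m$ has norm at most $1$ and is at least $\delta^2$. It remains to write $1/m=\bar m/|m|^2$.\quad$\Box$\\

\textbf{Proof of Proposition \ref{pr_circle}.} Fix $\eta\in(0,1)$. We construct multipliers $R_k$ on $\Z$ and trigonometric polynomials $x_k$ with $\|x_k\|_p=1$ such that
\[
|R_k|\le\eta,\qquad\|T_{R_k}x_k-x_k\|_p\le1/k,\qquad\|R_1+\ldots+R_k\|\le1+\eta(1-2^{-k}).
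\]
The support of $R_k$ and the spectrum of $x_k$ will lie in a finite set $\Lambda_k$, and these sets will be pairwise disjoint.

Suppose that the first $k-1$ steps are done. Put $P:=R_1+\ldots+R_{k-1}$, $K:=1+\eta(1-2^{1-k})$ and $\e:=\eta2^{-k}/3$. Choose $L\ge1$ with $L^{1-p}\sum_n|P(n)|\le\e$. We apply Lemma~\ref{lm_example} with $G=\T$, approximate the vector by a trigonometric polynomial, and multiply the multiplier by a Fej\'er multiplier of high order. This gives a finitely supported $R'$ and a trigonometric polynomial $x'$ with
\[
\|R'\|\le1,\qquad|R'|\le\e/L,\qquad\|x'\|_p=1,\qquad\|T_{R'}x'-x'\|_p\le1/k.
\]
For a large integer $J$, define $R_k(J(2n+1)):=R'(n)$, $n\in\Z$, and $R_k:=0$ elsewhere. Let $x_k(t):=e^{iJt}x'(2Jt)$. The projection onto the frequencies in $J+2J\Z$ is a contraction, so $\|R_k\|\le1$. All the requirements except the bound for $\|P+R_k\|$ are now clear for large $J$.

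Let $\|f\|_p=1$, $u:=T_Pf$ and $v:=T_{R_k}f$. Write $f=f_1+f_2$ with $f_1:=f\mathbf 1_{\{|f|\le L\}}$. Then
\[
\|T_Pf_2\|_p\le\|f_2\|_1\sum_n|P(n)|\le\e,\qquad\|T_{R_k}f_1\|_p\le\|T_{R_k}f_1\|_2\le\e.
\]
So $\|u\|_p\le K\|f_1\|_p+\e$ and $\|v\|_p\le\|f_2\|_p+\e$. Hence $(\|u\|_p^p+\|v\|_p^p)^{1/p}\le K+2\e$. Since $p<2$, we have $|u+v|^p+|u-v|^p\le2(|u|^p+|v|^p)$. Therefore at least one of the norms $\|u\pm v\|_p$ is at most $K+2\e$.

Translation by $\pi/J$ changes the sign of $v$. If $J$ is large, it changes $u$ by at most $\e$ in norm, uniformly in $f$. So the two norms $\|u\pm v\|_p$ differ by at most $\e$. Thus $\|P+R_k\|\le K+3\e=1+\eta(1-2^{-k})$, and the construction is complete.

The pointwise sum $R:=\sum_kR_k$ satisfies $\|R\|\le1+\eta$, $|R|\le\eta$ and $\|T_Rx_k-x_k\|_p\to0$. Put $a:=(1+\eta-R)/\sqrt\eta$, so that $T_a$ is accretive, and define
\[
m:=\frac{1-R}{1+\eta+\sqrt\eta-R}=1-\frac1{1+a}-\frac{\sqrt\eta}{1+a}.
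\]
By Lemma~\ref{lm_two}$(b)$ and (F2), $\|m\|\le C_p+\sqrt\eta$. Also $|1/m|\le1+(\eta+\sqrt\eta)/(1-\eta)$. Since $\|T_mx_k\|_p\to0$, we have $1/m\notin M_p(\Z)$. For any $\delta<1/C_p$, the multiplier $m/\|m\|$ belongs to $\B_p(\delta,\T)$ once $\eta$ is small enough.\quad$\Box$

\end{document}
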